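\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wh}{\widehat}
\newcommand{\rf}{\par\noindent\hangindent=1.5em}

\begin{document}

\begin{center}
{\bf\Large Polynomial Time Approximation of Matrix Rigidity\\[3pt] Using Random Nonsingular Submatrices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Data matrices are often of low rank apart from a few arbitrary errors. The $\ell_0$ low rank approximation problem, also called matrix rigidity, asks for a matrix of rank at most $k$ that differs from the input in the fewest entries. The known polynomial time guarantees for general $k$ inflate the rank by a logarithmic factor. We give an algorithm that samples one nonsingular submatrix by a random walk and rebuilds the input from its rows and columns. It has three features. First, it achieves approximation ratio $O(k^2)$ with rank at most $k$, over every field and in polynomial time for all $k$. Second, if rank $k+t$ is allowed, where $0\le t\le k$, the ratio drops to $O(k^2/(t+1))$. Third, the same bounds hold for the loss $\sum_{a,b}|\cdot|^p$ with $0<p\le1$. We also prove a matching lower bound for the $\ell_0$ loss over finite fields. If learning parity with low noise is hard, then no polynomial time algorithm attains the ratio $k^{2-\varepsilon}/(t+1)$. Under this assumption, the trade-off between rank and accuracy is therefore determined up to a factor $k^{\varepsilon}$.

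\medskip
\noindent{\bf KEY WORDS:} Matrix rigidity; $\ell_0$ low rank approximation; Cross approximation; Matroid basis sampling; Learning parity with noise.
\end{abstract}

\section{INTRODUCTION}

Low rank approximation is a basic tool for describing large data matrices. When some entries are grossly corrupted, it is natural to count the entries on which the approximation is wrong and to ignore the sizes of the errors. This loss underlies robust principal component analysis (Cand\`es et al., 2011). Its optimal value is also the rigidity of the matrix, which Valiant (1977) introduced to study linear circuits.

The problem is NP-hard even for rank $k=1$ (Dan et al., 2018; Gillis and Vavasis, 2018). Convex programming recovers the low rank part under incoherence conditions (Cand\`es et al., 2011), but these conditions do not cover arbitrary inputs. Approximation algorithms have therefore been studied. For fixed $k$, approximation schemes are given by Ban et al.\ (2019) and Fomin et al.\ (2019) over small finite fields, and by Cohen-Addad et al.\ (2024) over the reals. Their running times are at least exponential in $k$.

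Much less is known when $k$ is part of the input. For a real matrix with $n$ columns, Bringmann et al.\ (2017) obtain the ratio $O(k^2)$ in time $n^{O(k)}$. In polynomial time they obtain the ratio $O(k^2\log(n/k))$, but with output rank $O(k\log(n/k))$, and they leave the optimal factor open. On the negative side, Cohen-Addad et al.\ (2024) show that a ratio of order $\log n$ is NP-hard to achieve. Alekhnovich (2011) shows, under average case assumptions, that non-rigid matrices are hard to tell from random ones. Polynomial time algorithms with rank $k$ and ratio $\poly(k\log n)$ exist for entrywise $\ell_p$ losses with $p\ge1$ (Song et al., 2017; Chierichetti et al., 2017). To our knowledge, no such algorithm was known for $p=0$ or for $0<p<1$.

In this work we give such an algorithm, and we show that its ratio for $p=0$ is essentially the best possible. The algorithm selects a set $I$ of rows and a set $J$ of columns, and predicts every other entry from them. The pair $(I,J)$ is drawn from all nonsingular square submatrices, with a weight that is exponential in its size. A single parameter of this weight keeps both the size and the prediction error small. The sample is produced by a basis exchange walk on a matroid.

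Our results improve on the earlier ones in three respects. First, we obtain the ratio $O(k^2)$ with rank at most $k$, and for an $m\times n$ matrix with $m\le n$ we use only $O(m^2n\log^2n)$ field operations. Second, with rank at most $2k$ we obtain the ratio $O(k)$, so neither the rank nor the ratio depends on $n$. Third, we prove that the whole curve $k^2/(t+1)$ for rank $k+t$ is optimal up to $k^\varepsilon$. This lower bound concerns finite fields and assumes the hardness of learning parity with noise (LPN). The upper bounds are unconditional.

Section 2 describes the problem and the algorithm. Section 3 establishes the approximation guarantee, and Section 4 the lower bound. Section 5 lists some remaining questions. The proofs are collected in Appendices A--C.

\section{RANDOM CROSS APPROXIMATION}

\subsection{Matrix Rigidity and Cross Approximation}

Let $A\in\F^{m\times n}$. By transposing, we may assume $m\le n$. We treat two settings together.
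\begin{itemize}
\item[(S1)] $\F$ is any field and $p=0$. Put $\phi(0)=0$ and $\phi(x)=1$ for $x\neq0$.
\item[(S2)] $\F=\mathbb R$, the matrix $A$ is rational, and $p\in(0,1]$ is a fixed rational number. Put $\phi(x)=|x|^p$.
\end{itemize}
In both settings $\phi(\pm1)=1$, the function $\phi$ vanishes only at zero, and
\begin{equation}\label{phi}
\phi(xy)=\phi(x)\phi(y),\qquad \phi(x+y)\le\phi(x)+\phi(y).
\end{equation}
For a matrix $S$ and an integer $k\ge1$, define
\[
\cost(S)=\sum_{a,b}\phi(S_{ab}),\qquad \OPT_k(A)=\min_{\rank L\le k}\cost(A-L).
\]
In (S1), $\OPT_k(A)$ is the rigidity of $A$ for rank $k$. We allow the output to have rank at most $k+t$, where $t\ge0$ is an integer, and we always compare its cost with $\OPT_k(A)$. The case $t=0$ is the original problem. If $\rank A\le k+t$, we return $A$. Hence we assume $\rank A>k+t$ from now on.

A {\it block} is a pair $(I,J)$ of a row set and a column set with $|I|=|J|$. This common number is its {\it size}. The empty block has determinant $1$. If the submatrix $A_{IJ}$ is nonsingular, its {\it cross approximation} (Goreinov et al., 1997) is
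\[
\wh A^{IJ}=A_{\cdot J}\,(A_{IJ})^{-1}A_{I\cdot}.
\]
It has rank $|I|$, and it is zero for the empty block. Its error is given by the Schur complement formula, which we record as a lemma.

\begin{lemma}\label{schur}
Let $A_{IJ}$ be nonsingular. Then $A-\wh A^{IJ}$ vanishes on the rows in $I$ and on the columns in $J$. For $a\notin I$ and $b\notin J$,
\[
\det A_{I\cup\{a\},J\cup\{b\}}=\pm\det A_{IJ}\cdot(A-\wh A^{IJ})_{ab}.
\]
\end{lemma}

In (S1), the lemma says that the number of wrong entries equals the number of ways to enlarge the block to a nonsingular one. A good block should therefore be small and have few such extensions.

\subsection{A Distribution on Blocks}

For any matrix $S$, let $Z_j(S)$ be the sum of $\phi(\det S_{IJ})$ over all blocks of size $j$. In (S1), this counts the nonsingular $j\times j$ submatrices. For $\lambda>0$, define
\begin{equation}\label{mu}
\mu_\lambda(I,J)=\frac{\lambda^{|I|}\phi(\det A_{IJ})}{Z},\qquad Z=\sum_{j=0}^m\lambda^jZ_j(A).
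\end{equation}
The size of the block is random. A large $\lambda$ favors blocks with few extensions, whereas a small $\lambda$ favors small blocks. We will see that a value of order $(t+1)/\OPT_k(A)$ meets both needs.

\begin{remark}
Determinantal weights have a long history in low rank approximation. Volume sampling of columns is due to Deshpande et al.\ (2006). Zamarashkin and Osinsky (2018) average cross approximations of a fixed size with weights $(\det A_{IJ})^2$ to bound the Frobenius error. Proposition \ref{error} below adapts their averaging step. Dan et al.\ (2019) use $p$th powers of determinants to analyze column selection for $p\ge1$. In the Frobenius case, sums of squared minors are related to the optimum through singular values. That tool is not available for the $\ell_0$ loss, and Proposition \ref{size} takes its place.
\end{remark}

\subsection{Sampling by Basis Exchange}

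Let $M=[\Id_m\mid A]$, and let $E$ index its $m+n$ columns. To a block $(I,J)$ we associate the set $B\subset E$ consisting of the unit columns $e_a$ with $a\notin I$ and the columns of $A$ indexed by $J$. This is a bijection between blocks and $m$-subsets of $E$, and
\begin{equation}\label{basis}
\det M_B=\pm\det A_{IJ}.
\end{equation}
Thus nonsingular blocks correspond to bases of the column matroid of $M$. This correspondence is classical (Kung, 1978; Schrijver, 1979). Put $\omega_v=1$ for a unit column $v$ and $\omega_v=\lambda$ for a column $v$ of $A$. The sampler is as follows.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
{\bf Algorithm 1: Basis Exchange Walk}\\
{\bf Input:} matrix $A$; weight $\lambda$; number of steps $T$.
\begin{itemize}
\item[] {\sc Step 1.} Let $B$ be the set of unit columns, and let $W=M_B^{-1}M=M$.
\item[] {\sc Step 2.} Repeat $T$ times. Draw $u\in B$ uniformly. Draw $v\in E$ with probability proportional to $\omega_v\phi(W_{uv})$. Replace $u$ by $v$ in $B$, and update $W=M_B^{-1}M$ by one Gauss--Jordan pivot.
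\item[] {\sc Step 3.} Return the block corresponding to $B$.
\end{itemize}
\end{minipage}}
\medskip

Here the rows of $W$ are indexed by $B$, and the choice $v=u$ is allowed. Each step takes $O(mn)$ field operations.

\subsection{The Approximation Algorithm}

The optimum is unknown, so we search over powers of two. Let $\mathcal G$ be a finite set that contains some $g$ with $\OPT_k(A)\le g<2\,\OPT_k(A)$. In (S1), we take $\mathcal G=\{1,2,4,\ldots,2^{\lceil\log_2(mn)\rceil}\}$. The set $\mathcal G$ for (S2) and the walk length $T$ are specified in Appendix C.1.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
{\bf Algorithm 2: Random Cross Approximation}\\
{\bf Input:} matrix $A$; rank $k$; extra rank $t$.
\begin{itemize}
\item[] {\sc Step 1.} For each $g\in\mathcal G$, run Algorithm 1 three times independently with $\lambda=(t+1)/(4g)$.
\item[] {\sc Step 2.} Discard the blocks of size greater than $k+t$, and add the empty block.
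\item[] {\sc Step 3.} Among the remaining blocks, return the matrix $\wh A^{IJ}$ for which $\cost(A-\wh A^{IJ})$ is smallest.
\end{itemize}
\end{minipage}}
\medskip

\begin{remark}
The algorithms of Bringmann et al.\ (2017) first choose columns and then solve a nearest codeword problem approximately for each remaining column. To keep the rank equal to $k$, they enumerate all sets of $k$ columns. Algorithm 2 chooses rows and columns jointly and needs neither enumeration nor regression. Fan (2026) recently used random pivots to approximate a different problem, Euclidean metric repair in dimension $d$, within $O(d+d^2/\log n)$. His pivots are chosen one after another and are kept, whereas our walk also removes earlier pivots.
\end{remark}

\section{THEORETICAL PROPERTIES}

We first study an exact sample from $\mu_\lambda$. We then bound the time needed to produce such a sample, and finally combine the two results.

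\subsection{Properties of the Block Distribution}

The first property bounds the error. It holds for every matrix.

\begin{proposition}\label{error}
Let $(I,J)\sim\mu_\lambda$. For every integer $r\ge0$,
\[
\mathbb E\big[\cost(A-\wh A^{IJ})\,\mathbf 1\{|I|\le r\}\big]\le\frac{(r+1)^2}{\lambda}.
\]
\end{proposition}

The proof is in Appendix B.1. The second property bounds the size, and it is the only place where the optimal solution enters.

\begin{proposition}\label{size}
Let $\rank L\le k$ and $s=\cost(A-L)$. Let $(I,J)\sim\mu_\lambda$. For every integer $\tau\ge1$,
\[
\mathbb P\big(|I|\ge k+\tau\big)\le\frac{(\lambda s)^\tau e^{\lambda s}}{\tau!}.
\]
\end{proposition}

The proof is in Appendix B.2. In (S1) the idea is as follows. A nonsingular block of size at least $k+\tau$ splits into a nonsingular block of the error matrix $A-L$, of size at least $\tau$, and a nonsingular block of $A$. The error matrix has few nonsingular blocks, because it is sparse. Note that the bound involves neither $m$ nor $n$, and that it makes no assumption on $L$ or on the positions of the errors.

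\subsection{Convergence of the Walk}

\begin{proposition}\label{mix}
Let $\pi_0\in(0,e^{-1}]$ be a lower bound on the positive values of $\mu_\lambda$. If $T\ge m\{\log\log(1/\pi_0)+6\}$, then the output of Algorithm 1 is within total variation distance $0.05$ of $\mu_\lambda$.
\end{proposition}

This follows from the theory of log-concave polynomials (Anari et al., 2019; Cryan et al., 2021), as shown in Appendix B.3. It matters here that the size is not fixed. The nonsingular blocks of all sizes form the bases of one matroid, and $\lambda$ only reweights the elements of that matroid.

\subsection{Approximation Accuracy}

\begin{theorem}\label{main}
{\sc (Approximation Guarantee)} In both settings, Algorithm 2 returns a matrix $\wh A$ of rank at most $k+t$. With probability at least $2/3$,
\begin{equation}\label{ratio}
\cost(A-\wh A)\le\frac{33\,(k+t+1)^2}{t+1}\,\OPT_k(A).
\end{equation}
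In (S1), it uses $O(m^2n\log^2n)$ field operations. Over finite fields, over $\mathbb Q$, and in (S2), its running time is polynomial in the bit length of the input.
\end{theorem}

The proof is in Appendix C.1. The failure probability can be reduced by repetition, since the cost of an output can be computed. The choices $t=0$ and $t=k$ give the following.

\begin{corollary}\label{two}
In randomized polynomial time, one can find a matrix of rank at most $k$ with cost at most $33(k+1)^2\,\OPT_k(A)$. One can also find a matrix of rank at most $2k$ with cost at most $132(k+1)\,\OPT_k(A)$.
\end{corollary}

Two comments are in order. First, in (S1) the operation count exceeds that of ordinary Gaussian elimination by only $O(\log^2n)$. Second, in (S1) the proof of Proposition \ref{size} also applies when $L$ has entries in an extension of $\F$, while the output always has entries in $\F$. Consequently, passing to an extension field lowers the rigidity for rank $k$ by a factor of at most $33(k+1)^2$.

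\section{COMPUTATIONAL LOWER BOUND}

In this section we work in (S1) over a fixed finite field $\F_q$.

\subsection{Learning Parity with Noise}

An {\it $\eta$-noise} vector has independent entries. Each entry is a uniform nonzero element with probability $\eta$, and is zero otherwise. Let $G\in\F_q^{N\times k}$, $z\in\F_q^k$ and $y\in\F_q^N$ be uniform, and let $e\in\F_q^N$ be an $\eta$-noise vector, all independent. The problem $\mathrm{LPN}(k,N,\eta)$ is to distinguish $(G,Gz+e)$ from $(G,y)$. The {\it advantage} of a test is the difference between its two acceptance probabilities. We use the following assumption.

\begin{itemize}
\item[(C1)] {\sc (Low Noise LPN)} For every fixed $\delta\in(0,1)$, every randomized polynomial time test has advantage $k^{-\omega(1)}$ for $\mathrm{LPN}(k,60k,k^{\delta-1})$.
\end{itemize}

Condition (C1) says that a random linear code of constant rate is hard to decode from about $k^\delta$ errors. Alekhnovich (2011) used assumptions of this type for the nearest codeword problem and for public key encryption.

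\subsection{Planted and Null Matrices}

Fix $0\le t\le k$, and put $\tau=t+1$, $K=k+\tau$ and $N=20K\le60k$. We compare two random $N\times N$ matrices,
\begin{equation}\label{models}
A_{\rm plant}=GH^\top+UV^\top,\qquad A_{\rm null}=XY^\top.
\end{equation}
Here $G,H\in\F_q^{N\times k}$ and $X,Y\in\F_q^{N\times K}$ are uniform. The columns of $U,V\in\F_q^{N\times\tau}$ are $\eta$-noise vectors. All of these are independent. The planted matrix is brought to rank at most $k$ by removing $UV^\top$, which has at most $\tau\eta^2N^2$ nonzero entries in expectation. In contrast, the rank of the null matrix is expensive to lower even by one.

\begin{proposition}\label{robust}
With probability at least $1-4q^{-2K}$, every matrix of rank at most $K-1$ differs from $A_{\rm null}$ in more than $K^2$ entries.
\end{proposition}

\begin{proposition}\label{hybrid}
Suppose that a test distinguishes $A_{\rm plant}$ from $A_{\rm null}$ with advantage $\gamma$. Then one call to it, together with polynomial additional time, gives advantage $\gamma/(2\tau)$ for $\mathrm{LPN}(k,N,\eta)$.
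\end{proposition}

The proofs are in Appendices B.4 and B.5.

\subsection{Hardness of Approximation}

\begin{theorem}\label{hard}
{\sc (Reduction from LPN)} Let $k\ge2$ and $0\le t\le k$. Suppose that an algorithm, given any $A\in\F_q^{N\times N}$, returns with probability at least $2/3$ a matrix $\wh A$ with
\[
\rank\wh A\le k+t,\qquad\cost(A-\wh A)\le\alpha\,\OPT_k(A).
\]
If $\alpha(t+1)\eta^2\le1/4000$, then one call to it, together with polynomial additional time, gives advantage at least $1/\{4(t+1)\}$ for $\mathrm{LPN}(k,N,\eta)$.
\end{theorem}

\begin{corollary}\label{tight}
Assume (C1). Let $\varepsilon\in(0,1)$, and let $t=t(k)\in\{0,\ldots,k\}$ be computable in polynomial time. No randomized polynomial time algorithm with output rank at most $k+t$ has approximation ratio $k^{2-\varepsilon}/(t+1)$. For $t=0$, no such algorithm has ratio $N^{2-\varepsilon}$ on $N\times N$ matrices.
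\end{corollary}

Both statements are proved in Appendix C.2. For $t\le k$, the ratio in (\ref{ratio}) is $O(k^2/(t+1))$. Hence Theorem \ref{main} and Corollary \ref{tight} match along the entire curve, up to $k^\varepsilon$.

\begin{remark}
Deriving the hardness of rigidity from pseudorandom noisy linear systems is an idea of Alekhnovich (2011), who compares non-rigid matrices with fully random ones. Adding independent noise of rate $\eta$ to a low rank matrix creates a gap of order $1/\eta$. This cannot go much beyond $k$, because LPN is easy when $\eta$ is about $1/k$. The model (\ref{models}) uses LPN once for the rows and once for the columns, so its gap is of order $1/(\tau\eta^2)$. The null matrix then has rank only $k+\tau$, which is why Proposition \ref{robust} is needed.
\end{remark}

\section{CONCLUDING REMARKS}

We have shown that sampling nonsingular submatrices approximates matrix rigidity within $O(k^2)$ in polynomial time, without increasing the rank. For $t\le k$, an increase of the rank by $t$ divides the ratio by a factor of order $t+1$. Over finite fields and under (C1), this trade-off is optimal up to $k^\varepsilon$.

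Three questions remain. First, our lower bound rests on an average case assumption and covers only the $\ell_0$ loss over finite fields. It would be valuable to prove NP-hardness with the same exponent, and to treat the reals. We make no claim of optimality for $p>0$. Next, the algorithm is randomized, and we do not know a deterministic one with the same guarantee. Finally, the running time does not benefit from small $k$ or from a sparse input, and a faster sampler may exist in these cases.

\section*{REFERENCES}
{\small
\rf Alekhnovich, M. (2011), ``More on average case vs approximation complexity,'' {\it Computational Complexity}, 20.
\rf Anari, N., Liu, K., Oveis Gharan, S., and Vinzant, C. (2019), ``Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid,'' {\it STOC}.
\rf Anari, N., Oveis Gharan, S., and Vinzant, C. (2018), ``Log-concave polynomials, entropy, and a deterministic approximation algorithm for counting bases of matroids,'' {\it FOCS}.
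\rf Ban, F., Bhattiprolu, V., Bringmann, K., Kolev, P., Lee, E., and Woodruff, D. P. (2019), ``A PTAS for $\ell_p$-low rank approximation,'' {\it SODA}.
\rf Br\"and\'en, P. and Huh, J. (2020), ``Lorentzian polynomials,'' {\it Annals of Mathematics}, 192.
\rf Bringmann, K., Kolev, P., and Woodruff, D. P. (2017), ``Approximation algorithms for $\ell_0$-low rank approximation,'' {\it NIPS}; arXiv:1710.11253.
\rf Cand\`es, E. J., Li, X., Ma, Y., and Wright, J. (2011), ``Robust principal component analysis?'' {\it Journal of the ACM}, 58.
\rf Chierichetti, F., Gollapudi, S., Kumar, R., Lattanzi, S., Panigrahy, R., and Woodruff, D. P. (2017), ``Algorithms for $\ell_p$ low-rank approximation,'' {\it ICML}.
\rf Cohen-Addad, V., Fan, C., Ghoshal, S., Lee, E., de Mesmay, A., Newman, A., and Wang, T. C. (2024), ``A PTAS for $\ell_0$-low rank approximation: solving dense CSPs over reals,'' {\it SODA}; arXiv:2311.00892.
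\rf Cryan, M., Guo, H., and Mousa, G. (2021), ``Modified log-Sobolev inequalities for strongly log-concave distributions,'' {\it Annals of Probability}, 49.
\rf Dan, C., Hansen, K. A., Jiang, H., Wang, L., and Zhou, Y. (2018), ``Low rank approximation of binary matrices: column subset selection and generalizations,'' {\it MFCS}.
\rf Dan, C., Wang, H., Zhang, H., Zhou, Y., and Ravikumar, P. (2019), ``Optimal analysis of subset-selection based $L_p$ low-rank approximation,'' {\it NeurIPS}.
\rf Deshpande, A., Rademacher, L., Vempala, S., and Wang, G. (2006), ``Matrix approximation and projective clustering via volume sampling,'' {\it Theory of Computing}, 2.
\rf Fan, C. (2026), ``The approximation complexity of Euclidean metric repair,'' arXiv:2611.40693.
\rf Fomin, F. V., Golovach, P. A., Lokshtanov, D., Panolan, F., and Saurabh, S. (2019), ``Approximation schemes for low-rank binary matrix approximation problems,'' {\it ACM Transactions on Algorithms}, 16.
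\rf Gillis, N. and Vavasis, S. A. (2018), ``On the complexity of robust PCA and $\ell_1$-norm low-rank matrix approximation,'' {\it Mathematics of Operations Research}, 43.
\rf Golovnev, A., Regev, O., and Weinstein, O. (2018), ``The minrank of random graphs,'' {\it IEEE Transactions on Information Theory}, 64.
\rf Goreinov, S. A., Tyrtyshnikov, E. E., and Zamarashkin, N. L. (1997), ``A theory of pseudoskeleton approximations,'' {\it Linear Algebra and its Applications}, 261.
\rf Kung, J. P. S. (1978), ``Bimatroids and invariants,'' {\it Advances in Mathematics}, 30.
\rf Schrijver, A. (1979), ``Matroids and linking systems,'' {\it Journal of Combinatorial Theory, Series B}, 26.
\rf Song, Z., Woodruff, D. P., and Zhong, P. (2017), ``Low rank approximation with entrywise $\ell_1$-norm error,'' {\it STOC}.
\rf Valiant, L. G. (1977), ``Graph-theoretic arguments in low-level complexity,'' {\it MFCS}.
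\rf Zamarashkin, N. L. and Osinsky, A. I. (2018), ``On the existence of a nearly optimal skeleton approximation of a matrix in the Frobenius norm,'' {\it Doklady Mathematics}, 97.
\par}

\section*{APPENDIX A: Notation and Useful Lemmas}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

For $\ell\times\ell$ matrices $C$ and $D$, multilinearity and the Laplace expansion give
\begin{equation}\label{laplace}
\det(C+D)=\sum_{|P|=|Q|}\pm\det D_{PQ}\,\det C_{P^cQ^c}.
\end{equation}
The sum runs over all blocks $(P,Q)$, and each sign depends only on $(P,Q)$.

\begin{lemma}\label{cancel}
Let $C,D\in\F^{\ell\times\ell}$ and $1\le\tau\le\ell$. If $\rank(C-D)\le\ell-\tau$, then
\[
\phi(\det C)\le\sum_{j=\tau}^{\ell}\binom{j-1}{\tau-1}\sum_{|P|=|Q|=j}\phi(\det D_{PQ})\,\phi(\det C_{P^cQ^c}).
\]
\end{lemma}

\begin{proof}
Write $f(z)=\det(C-zD)=\sum_{j=0}^{\ell}c_jz^j$. By (\ref{laplace}),
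\begin{equation}\label{cj}
c_0=\det C,\qquad c_j=\sum_{|P|=|Q|=j}\pm\det D_{PQ}\,\det C_{P^cQ^c}.
\end{equation}
Now apply (\ref{laplace}) to $f(1+y)=\det\{(C-D)-yD\}$. Every term in the coefficient of $y^i$ contains a minor of $C-D$ of order $\ell-i$. For $i<\tau$, all such minors vanish. Therefore
\[
\sum_{j=0}^{\ell}\binom ji c_j=0\qquad(i=0,\ldots,\tau-1).
\]
Multiply the $i$th equation by $(-1)^i$ and add. The integer $\sum_{i<\tau}(-1)^i\binom ji$ equals $1$ for $j=0$. For $j\ge1$ it equals $(-1)^{\tau-1}\binom{j-1}{\tau-1}$, which is zero when $j<\tau$. Hence, in any characteristic,
\[
c_0=(-1)^\tau\sum_{j=\tau}^{\ell}\binom{j-1}{\tau-1}c_j.
\]
By subadditivity, $\phi(hx)\le h\phi(x)$ for every positive integer $h$. The lemma now follows from (\ref{phi}) and (\ref{cj}).
\end{proof}

\begin{lemma}\label{sparse}
For every matrix $S$ and every $j\ge1$, we have $Z_j(S)\le\cost(S)^j/j!$.
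\end{lemma}

\begin{proof}
Expand each minor by the Leibniz formula and apply (\ref{phi}). This bounds $Z_j(S)$ by the sum of $\prod_{(a,b)\in\Gamma}\phi(S_{ab})$ over all sets $\Gamma$ of $j$ positions lying in distinct rows and distinct columns. Each such $\Gamma$ occurs $j!$ times in the expansion of $\{\sum_{a,b}\phi(S_{ab})\}^j$, and all terms of that expansion are nonnegative.
\end{proof}

A polynomial with nonnegative coefficients is {\it strongly log-concave} if it and all its nonzero partial derivatives, of every order, are log-concave on the positive orthant. We write $x^B=\prod_{v\in B}x_v$. The next lemma collects the published results that we use.

\begin{lemma}\label{known}
The following statements hold.
\begin{itemize}
\item[(a)] {\rm(Anari et al., 2018; Br\"and\'en and Huh, 2020.)} For every matroid, the sum of $x^B$ over its bases $B$ is strongly log-concave.
\item[(b)] {\rm(Anari et al., 2019.)} Let $M$ be a real matrix with $m$ rows and rank $m$, and let $0<\beta\le1$. Then $\sum_{|B|=m}|\det M_B|^{2\beta}x^B$ is strongly log-concave.
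\item[(c)] {\rm(Cryan et al., 2021.)} Let $\pi$ be a distribution on the $m$-subsets of a finite set such that $\sum_B\pi(B)x^B$ is strongly log-concave. Let $\pi_{\min}$ be its least positive value. Consider the walk that deletes a uniform element $u$ of the current set $B$, and then moves to an $m$-set $B'\supset B\setminus\{u\}$ with probability proportional to $\pi(B')$. From any start in the support, its mixing time to total variation distance $\xi$ is at most
\[
m\big\{\log\log(1/\pi_{\min})+\log(1/(2\xi^2))\big\}.
\]
\end{itemize}
\end{lemma}

\section*{APPENDIX B: Proof of Propositions}
\renewcommand{\theequation}{B.\arabic{equation}}
\setcounter{equation}{0}

\subsection*{Appendix B.1: Proof of Proposition \ref{error}}

For a nonsingular block $(I,J)$, Lemma \ref{schur} and (\ref{phi}) give
\[
\phi(\det A_{IJ})\,\cost(A-\wh A^{IJ})=\sum_{a\notin I,\ b\notin J}\phi(\det A_{I\cup\{a\},J\cup\{b\}}).
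\]
Sum this identity over the nonsingular blocks of size $j$. A block of size $j+1$ appears on the right at most $(j+1)^2$ times, since each appearance is determined by the choice of $a$ and $b$ within it. The expectation in the proposition is therefore at most
\[
\frac1Z\sum_{j=0}^r\lambda^j(j+1)^2Z_{j+1}(A)\le\frac{(r+1)^2}{\lambda Z}\sum_{j=0}^r\lambda^{j+1}Z_{j+1}(A)\le\frac{(r+1)^2}{\lambda}.\qquad\Box
\]

\subsection*{Appendix B.2: Proof of Proposition \ref{size}}

Let $S=A-L$, and let $(I,J)$ be a block of size $\ell\ge k+\tau$. Then $\rank(A_{IJ}-S_{IJ})\le k\le\ell-\tau$. By Lemma \ref{cancel},
\[
\lambda^\ell\phi(\det A_{IJ})\le\sum_{j=\tau}^{\ell}\binom{j-1}{\tau-1}\sum_{\substack{P\subset I,\ Q\subset J\\|P|=|Q|=j}}\lambda^j\phi(\det S_{PQ})\cdot\lambda^{\ell-j}\phi(\det A_{I\setminus P,J\setminus Q}).
\]
Sum this over all blocks $(I,J)$ of size at least $k+\tau$. The two blocks $(P,Q)$ and $(I\setminus P,J\setminus Q)$ together determine $(I,J,P,Q)$. All terms are nonnegative, so we may let these two blocks range independently. This gives
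\[
Z\cdot\mathbb P(|I|\ge k+\tau)\le\Big\{\sum_{j\ge\tau}\binom{j-1}{\tau-1}\lambda^jZ_j(S)\Big\}\cdot Z.
\]
Finally, use Lemma \ref{sparse} and $\binom{j-1}{\tau-1}\le\binom j\tau$ to obtain
\[
\mathbb P(|I|\ge k+\tau)\le\sum_{j\ge\tau}\binom j\tau\frac{(\lambda s)^j}{j!}=\frac{(\lambda s)^\tau e^{\lambda s}}{\tau!}.\qquad\Box
\]

\subsection*{Appendix B.3: Proof of Proposition \ref{mix}}

By (\ref{basis}), the distribution $\mu_\lambda$ corresponds to
\[
\pi(B)\propto\phi(\det M_B)\prod_{v\in B}\omega_v,\qquad|B|=m.
\]
The polynomial $\sum_B\phi(\det M_B)x^B$ is strongly log-concave. In (S1) this is Lemma \ref{known}(a), and in (S2) it is Lemma \ref{known}(b) with $\beta=p/2$. The substitution $x_v\mapsto\omega_vx_v$ preserves the property, because it is a positive rescaling of the variables. Hence Lemma \ref{known}(c) applies to $\pi$.

It remains to identify the walk. For $v\in B\setminus\{u\}$ we have $W_{uv}=0$, so such an element is never drawn. For every other $v$, Cramer's rule gives $\det M_{(B\setminus\{u\})\cup\{v\}}=\pm W_{uv}\det M_B$. Thus
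\[
\pi\big((B\setminus\{u\})\cup\{v\}\big)=\frac{\pi(B)}{\omega_u}\,\omega_v\phi(W_{uv}),
\]
and Algorithm 1 runs exactly the walk of Lemma \ref{known}(c). It starts from the empty block, which lies in the support. Taking $\xi=0.05$ and noting that $\log200<6$ completes the proof. \hfill$\Box$

\subsection*{Appendix B.4: Proof of Proposition \ref{robust}}

We first show that the column space of $X$ has a small intersection with every subspace spanned by sparse vectors. We then apply a rank inequality. Counting by means of sparse bases is also used by Golovnev et al.\ (2018) in their study of minrank.

\medskip
\noindent{\sc Step 1.} Call a vector {\it light} if it has at most $K$ nonzero entries. Write $X_I$ for the rows of $X$ indexed by $I$. Call $X$ {\it good} if
\begin{equation}\label{good}
\dim\{z\in\F_q^K:X_Iz\in\mathcal U\}\le\sigma/2
\end{equation}
for every $I\subset\{1,\ldots,N\}$ with $|I|\ge N-K$, every $0\le\sigma\le2K$, and every subspace $\mathcal U\subset\F_q^I$ spanned by $\sigma$ light vectors. We claim that $X$ is good with probability at least $1-2q^{-2K}$.

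Fix $I$, $\sigma$ and $\mathcal U$, and put $h=\lfloor\sigma/2\rfloor+1\ge(\sigma+1)/2$. If (\ref{good}) fails, there are linearly independent $z_1,\ldots,z_h$ with $X_Iz_i\in\mathcal U$ for all $i$. For a fixed linearly independent tuple, the vectors $X_Iz_i$ are independent and uniform in $\F_q^I$. Since $|I|-\sigma\ge17K$, they all lie in $\mathcal U$ with probability at most $q^{-17Kh}$. There are at most $q^{Kh}$ tuples. So (\ref{good}) fails with probability at most $q^{-16Kh}\le q^{-8K(\sigma+1)}$.

The number of sets $I$ is at most $\sum_{i\le K}\binom Ni\le(20e)^K\le q^{6K}$. The number of light vectors is at most $\binom NKq^K\le q^{7K}$, so there are at most $q^{7K\sigma}$ choices of $\mathcal U$. The total failure probability is at most
\[
\sum_{\sigma\ge0}q^{6K+7K\sigma-8K(\sigma+1)}=q^{-2K}\sum_{\sigma\ge0}q^{-K\sigma}\le2q^{-2K}.
\]
The same bound holds for $Y$.

\medskip
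\noindent{\sc Step 2.} Let $X$ and $Y$ be good. Suppose that $S$ has at most $K^2$ nonzero entries and that $\rank(XY^\top-S)\le K-1$. Let $I$ and $J$ index the light rows and the light columns of $S$. Fewer than $K$ rows and fewer than $K$ columns fail to be light. Hence $|I|,|J|\ge N-K$.

Put $\sigma=\rank S_{IJ}$. Then $\sigma\le K+(K-1)<2K$. Factor $S_{IJ}=CD^\top$, where $C$ and $D$ have $\sigma$ columns and full column rank. The column space of $C$ is spanned by $\sigma$ columns of $S_{IJ}$, and these are light. Likewise, the column space of $D$ is spanned by $\sigma$ light vectors.

By (\ref{good}) for the zero subspace, $X_I$ has rank $K$. By (\ref{good}) for the column space of $C$, the column spaces of $X_I$ and $C$ meet in dimension at most $\sigma/2$. The same holds for $Y_J$ and $D$. Therefore
\[
\rank[X_I\mid C]\ge K+\sigma/2,\qquad\rank[Y_J\mid-D]\ge K+\sigma/2.
\]
Now $(XY^\top-S)_{IJ}=[X_I\mid C]\,[Y_J\mid-D]^\top$, and the inner dimension of this product is $K+\sigma$. Sylvester's rank inequality shows that its rank is at least $2(K+\sigma/2)-(K+\sigma)=K$. This is a contradiction. \hfill$\Box$

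\subsection*{Appendix B.5: Proof of Proposition \ref{hybrid}}

Let $\Sigma\in\F_q^{k\times\tau}$ and $U',V'\in\F_q^{N\times\tau}$ be uniform, and independent of each other and of $G,H,U,V$. We use two identities:
\begin{align}
GH^\top+UV^\top&=G(H-V\Sigma^\top)^\top+(G\Sigma+U)V^\top,\label{id1}\\
GH^\top+U'V^\top&=(G-U'\Sigma^\top)H^\top+U'(H\Sigma+V)^\top.\label{id2}
\end{align}
For $0\le i\le\tau$, let $U^{(i)}$ take its first $i$ columns from $U'$ and its other columns from $G\Sigma+U$. Let $V^{(i)}$ take its first $i$ columns from $V'$ and its other columns from $H\Sigma+V$. Define $\mathcal P_i$ as the law of $GH^\top+U^{(i)}V^\top$, and $\mathcal Q_i$ as the law of $GH^\top+U'(V^{(i)})^\top$.

The matrix $H-V\Sigma^\top$ is uniform and independent of $(G,\Sigma,U,V)$. So (\ref{id1}) shows that $\mathcal P_0$ is the law of $A_{\rm plant}$. The matrix $G-U'\Sigma^\top$ is uniform and independent of $(H,\Sigma,U',V)$. So (\ref{id2}) shows that $\mathcal P_\tau=\mathcal Q_0$. Finally, $\mathcal Q_\tau$ is the law of $[G\mid U'][H\mid V']^\top$, which is the law of $A_{\rm null}$.

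Given an LPN challenge $(G^*,y^*)$, choose uniformly one of the $2\tau$ pairs $(\mathcal P_{i-1},\mathcal P_i)$ and $(\mathcal Q_{i-1},\mathcal Q_i)$, where $1\le i\le\tau$. For a pair of the first kind, set $G=G^*$, use $y^*$ as the $i$th column of $U^{(i)}$, and generate everything else. The resulting matrix has law $\mathcal P_{i-1}$ if $y^*$ is a noisy codeword, and law $\mathcal P_i$ if $y^*$ is uniform. For a pair of the second kind, do the same with $H=G^*$ and $V^{(i)}$. Then apply the given test. The $2\tau$ differences of acceptance probabilities telescope to $\gamma$, so their average is $\gamma/(2\tau)$. \hfill$\Box$

\section*{APPENDIX C: Proof of Theorems}
\renewcommand{\theequation}{C.\arabic{equation}}
\setcounter{equation}{0}

\subsection*{Appendix C.1: Proof of Theorem \ref{main}}

Put $s=\OPT_k(A)>0$, $r=k+t$ and $\tau=t+1$. The rank bound holds by Step 2 of Algorithm 2.

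\medskip
\noindent{\sc Step 1 (Accuracy).} Consider the value $g\in\mathcal G$ with $s\le g<2s$. Then $\lambda=\tau/(4g)$ satisfies $\tau/8<\lambda s\le\tau/4$. Let $(I,J)\sim\mu_\lambda$. Proposition \ref{size} and the bound $\tau!\ge\sqrt{2\pi\tau}\,(\tau/e)^\tau$ give
\[
\mathbb P(|I|>r)\le\frac{(e^{5/4}/4)^\tau}{\sqrt{2\pi\tau}}\le\frac{e^{5/4}}{4\sqrt{2\pi}}<0.35,
\]
where we used $e^{5/4}<4$. Proposition \ref{error} and Markov's inequality give
\[
\mathbb P\big(|I|\le r,\ \cost(A-\wh A^{IJ})>4(r+1)^2/\lambda\big)\le0.25.
\]
Thus, with probability at least $0.4$,
\begin{equation}\label{success}
|I|\le r\quad\text{and}\quad\cost(A-\wh A^{IJ})\le\frac{4(r+1)^2}{\lambda}\le\frac{32(r+1)^2}{\tau}\,s.
\end{equation}

We choose $T$ as in Proposition \ref{mix}, which loses at most $0.05$ in probability. We also allow an error of $0.01/T$ in total variation in each step of the walk, so that its random choices can be made with finite precision. One run then satisfies (\ref{success}) with probability at least $0.34$. At least one of the three runs does so with probability at least $1-0.66^3>2/3$.

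In (S1), the costs are integers and are compared exactly. In (S2), it suffices to select a candidate whose cost is within a factor $33/32$ of the smallest. This proves (\ref{ratio}).

\medskip
\noindent{\sc Step 2 (Running time in (S1)).} Here $1\le s\le mn$, so the set $\mathcal G$ of Section 2.4 is valid and has $O(\log n)$ elements. Since $\tau\le m$, every $\lambda$ used lies between $1/(8mn)$ and $m$. There are at most $2^{m+n}$ blocks, and the weights of two nonsingular blocks differ by a factor of at most $(8mn)^m$. We may therefore take
\[
\pi_0=2^{-(m+n)}(8mn)^{-m},
\]
which gives $T=O(m\log n)$. Each step costs $O(mn)$ operations, and evaluating a candidate costs $O(m^2n)$. The total is $O(m^2n\log^2n)$. By Cramer's rule, every entry of $W$ is a ratio of two minors of $M$. Hence all entries have polynomial bit length over $\mathbb Q$.

\medskip
\noindent{\sc Step 3 (Running time in (S2)).} Multiplying $A$ by a common denominator does not affect approximation ratios. We may thus assume that its entries are integers of absolute value at most $2^h$, where $h$ is polynomial in the input length. Clearly $s\le\cost(A)\le mn2^h$.

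For a lower bound on $s$, choose a nonsingular $(k+1)\times(k+1)$ submatrix $C$ of $A$. Since $|\det C|\ge1$ and $\|C\|_{\rm op}\le m2^h$, its least singular value is at least $(m2^h)^{-k}$. If $C-D$ is singular, then $\sum_{a,b}|D_{ab}|\ge\|D\|_{\rm op}\ge(m2^h)^{-k}$. By subadditivity, $\cost(D)\ge(m2^h)^{-kp}$. Hence $s\ge(m2^h)^{-m}$.

Let $\mathcal G$ consist of all integer powers of two between $(m2^h)^{-m}$ and $2mn2^h$. This set is valid and has polynomial size. The absolute value of every nonzero minor of $A$ lies between $1$ and $(m2^h)^m$. So we may choose $\pi_0$ with $\log(1/\pi_0)$ polynomial in the input length, and $T$ is polynomial as well. The entries of $W$ and of the candidates are rational numbers of polynomial bit length. Their $p$th powers in absolute value can be computed in polynomial time to the relative accuracy required in Step 1. \hfill$\Box$

\subsection*{Appendix C.2: Proof of Theorem \ref{hard} and Corollary \ref{tight}}

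Given $A$, run the assumed algorithm. Accept if its output has rank at most $k+t=K-1$ and differs from $A$ in at most $K^2$ entries.

Suppose first that $A=A_{\rm plant}$. An entry of $UV^\top$ is nonzero with probability at most $\tau\eta^2$. By Markov's inequality, with probability at least $0.9$,
\[
\OPT_k(A)\le\cost(UV^\top)\le10\tau\eta^2N^2=4000\,\tau\eta^2K^2.
\]
On this event $\alpha\,\OPT_k(A)\le K^2$. Hence the test accepts with probability at least $0.9\cdot2/3=0.6$.

Suppose next that $A=A_{\rm null}$. By Proposition \ref{robust} and $K\ge3$, the test accepts with probability at most $4q^{-2K}\le1/16$. Its advantage is therefore at least $1/2$, and Proposition \ref{hybrid} proves Theorem \ref{hard}.

For the corollary, let $\alpha=k^{2-\varepsilon}/(t+1)$, $\delta=\varepsilon/4$ and $\eta=k^{\delta-1}$. Then $\alpha(t+1)\eta^2=k^{-\varepsilon/2}$, which is below $1/4000$ for large $k$. Keeping the first $N\le60k$ samples of an LPN instance, we obtain advantage at least $1/\{4(k+1)\}$ in polynomial time. This contradicts (C1). The last assertion follows by applying this result with $\varepsilon/2$, since $N^{2-\varepsilon}\le(60k)^{2-\varepsilon}\le k^{2-\varepsilon/2}$ for large $k$. \hfill$\Box$

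\end{document}
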